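\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\G}{\mathcal G}
\newcommand{\Z}{\mathcal Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title[Lagrangian MCF past singularities]{Lagrangian Mean Curvature Flow past singularities:\\ De Giorgi varifold solutions by minimizing movements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53E10, 53D12, 49Q20, 49Q15}
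\keywords{Lagrangian mean curvature flow, De Giorgi varifold solutions, minimizing movements, Hamiltonian isotopies, weak-strong uniqueness}

\begin{abstract}
We construct global weak solutions to Lagrangian mean curvature flow that remain Lagrangian after singularities, starting from any Lagrangian integral cycle in a closed K\"ahler manifold. They are De~Giorgi varifold solutions, with the slope of the area measured along Hamiltonian deformations, and they arise unconditionally from a minimizing movements scheme made of Hamiltonian isotopies. Every such solution coincides with the classical flow of a graded Lagrangian as long as the latter is smooth and embedded. It is a Brakke flow whenever it has bounded phase and is smooth, with multiplicity one, off a set of codimension two. The main tool is the nonlocal regularization of the $L^2$ metric due to Laux and Poiatti, which we apply to Hamiltonians.
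\end{abstract}

\maketitle

\section{Introduction}

A closed oriented Lagrangian submanifold $L$ of a Calabi-Yau manifold has a phase $e^{i\theta}$, and its mean curvature vector is $H=J\nabla\theta$ \cite{HarveyLawson}. The Mean Curvature Flow (MCF) issuing from $L$ stays Lagrangian while it is smooth \cite{Smoczyk}. If $L$ is graded, that is, if $\theta$ can be chosen real valued, the flow is generated by the Hamiltonian $\theta$ and
\[
 \frac{\d}{\d t}\mathrm{Area}(L_t)=-\int_{L_t}|\nabla\theta|^2\,\d\mathcal H^n .
\]
Lagrangian MCF is thus the gradient flow of the area in a Hamiltonian isotopy class, for the metric $\int_L|\nabla^Lf|^2$ on Hamiltonians $f$. Thomas and Yau \cite{ThomasYau} proposed to use it to find special Lagrangians. However, in a Calabi-Yau surface every embedded Lagrangian is Hamiltonian isotopic to one whose flow becomes singular in finite time, as shown by Neves \cite{Neves} (see \cite{StolarskiSu} for recent examples with precise dynamics). The program of Joyce \cite{Joyce} therefore calls for a flow that goes on after singularities and is still Lagrangian afterwards.

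The weak flows of Brakke \cite{Brakke} and Ilmanen \cite{Ilmanen} exist in any codimension, but nothing in their construction retains the Lagrangian condition, whose preservation in \cite{Smoczyk} rests on the maximum principle. Lagrangian continuations are known in particular situations: for explicit self-similar solutions \cite{LeeWang}, out of certain transverse double points \cite{BegleyMoore}, through neck pinches of surfaces \cite{LSS}, and under circle symmetry \cite{LotayOliveira}. On the variational side, Schoen and Wolfson \cite{SchoenWolfson} minimize the area directly among Lagrangians, and Li \cite{Li} has proposed a variational approach to the Thomas-Yau conjecture based on Lagrangian currents. The constraint then survives weak limits. The price is that the first variation of an area minimizer is only controlled along Hamiltonian vector fields \cite{Oh,SchoenWolfson}, and minimizers need not be branched minimal surfaces \cite{Wolfson}. The dynamic counterpart would be a minimizing movements scheme, for which one needs a distance. Yet the $L^2$ geodesic distance between submanifolds vanishes \cite{MichorMumford}, and the substitute of Almgren-Taylor-Wang \cite{ATW} and Luckhaus-Sturzenhecker \cite{LS}, now known to produce Brakke flows \cite{DeGennaroStuvard}, is designed for boundaries of sets. To our knowledge, no global weak solution that stays Lagrangian has been constructed for general initial data.

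The purpose of this paper is to construct one. We build on the idea of Laux and Poiatti \cite{LP}, who removed the degeneracy of the $L^2$ metric on hypersurfaces by adding to it a small nonlocal term, given by an elliptic operator on the ambient space. We add such a term at the level of Hamiltonians. For Lagrangian cycles $T,S$ in a K\"ahler manifold $M$ we set
\begin{equation}\label{proxy}
 d_\alpha^2(T,S):=\inf\Big\{\int|\nabla^Tu|^2\,\d\|T\|+\alpha\|u\|_{H^k(M)}^2:\ S=(\Phi^u_1)_\#T\Big\},
\end{equation}
where $\nabla^T$ is the tangential gradient and $\Phi^u$ is the Hamiltonian flow of $u$. We take $k$ so large that $u$ generates a flow of diffeomorphisms. Each step of the scheme is then a Hamiltonian isotopy, so the Lagrangian condition holds exactly. Moreover, if the time step $h$ is much smaller than $\alpha$, each step is a small perturbation of a coercive quadratic problem. This gives the sharp dissipation rate without the De~Giorgi interpolant and the results on hypersurfaces used in \cite{LP}, in every dimension and in a single limit $h,\alpha\to0$.

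Theorem \ref{thm1} shows that every limit of the scheme is a De~Giorgi varifold solution. This is the notion of Hensel and Laux \cite{HenselLaux}, with the slope restricted to variations that respect the constraint, as is done for the volume constraint in \cite{LP}. Two further results show that the notion determines the motion. Theorem \ref{thm2} is a weak-strong uniqueness principle for graded flows. Theorem \ref{thm3} states that a solution with bounded phase and a small singular set, such as the conical points and double points expected in \cite{Joyce}, is a Brakke flow. We do not prove that the solutions always have this regularity, and the conjectures of \cite{ThomasYau,Joyce} are not settled here; see Remark \ref{limits}.

Several other ingredients have known origins. Pairing a current with a varifold goes back to \cite{Ilmanen}, and moving a surface by a smoothed velocity to \cite{Brakke}. Sobolev norms that generate diffeomorphisms are standard in shape analysis \cite{DGM}. The uniqueness proof follows the relative energy method of \cite{JerrardSmets,FHLS,HenselLaux}; see also \cite{MiuraRupp} for calibration energies in higher codimension.

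\section{Main results}

Let $(M,g,J,\omega)$ be a closed K\"ahler manifold of complex dimension $n\ge1$. Let $\G$ be the compact manifold of pairs $(x,\xi)$, where $\xi$ is a unit simple $n$-vector orienting a Lagrangian plane in $T_xM$, and fix a Riemannian metric on $\G$. We write $P_\xi$ for the orthogonal projection onto this plane, $\Div_\xi X:=\mathrm{tr}(P_\xi\nabla X)$, and $X_\psi:=J\nabla\psi$ for the Hamiltonian field of a function $\psi$. As $J$ maps a Lagrangian plane onto its orthogonal complement,
\begin{equation}\label{normalpart}
 (I-P_\xi)X_\psi=JP_\xi\nabla\psi .
\end{equation}
By a \emph{varifold} we mean a finite Radon measure $\mu$ on $\G$. Its energy is $E[\mu]:=\mu(\G)$, its first variation is $\delta\mu(X):=\int\Div_\xi X\,\d\mu$, and its \emph{slope} is given by
\begin{equation}\label{slope}
 \frac12|\partial E|^2(\mu):=\sup_{\psi\in C^\infty(M)}\Big(-\delta\mu(X_\psi)-\frac12\int|P_\xi\nabla\psi|^2\,\d\mu\Big).
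\end{equation}
The slope is weakly* lower semicontinuous, being a supremum of continuous functions.

A \emph{Lagrangian cycle} is an integral $n$-current $T$ in $M$ with $\partial T=0$ whose tangent planes are almost everywhere Lagrangian. The last condition is equivalent to $T\llcorner\omega=0$, so it passes to weak limits. We denote by $\mu_T$ the image of $\|T\|$ under $x\mapsto(x,\vec T(x))$, and by $E[T]=E[\mu_T]$ the mass of $T$. We call a smooth oriented Lagrangian \emph{graded} if $H=J\nabla\theta$ for a real valued function $\theta$ on it. In a Calabi-Yau manifold this means that its Maslov class vanishes.

\begin{definition}[Admissible couples of evolving cycles and varifolds]\label{admissible}
Let $T=(T_t)_{t\ge0}$ be a family of Lagrangian cycles and $\mu=(\mu_t)_{t>0}$ a weakly* measurable family of varifolds. We call $(T,\mu)$ admissible if, for almost every $t$ and all smooth $n$-forms $\phi$,
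\begin{equation}\label{compatibility}
 T_t(\phi)=\int\phi(\xi)\,\d\mu_t .
\end{equation}
\end{definition}

\begin{definition}[Varifold solutions to Lagrangian Mean Curvature Flow]\label{weaksol}
An admissible couple $(T,\mu)$ is a varifold solution with initial datum $T_0$ if the following holds.
\begin{enumerate}
\item \textit{(Normal velocity).} There is a field $V(t,x,\xi)\in T_xM$, with $P_\xi V=0$ and square integrable with respect to $\mu_t\,\d t$, such that for all $t\ge0$ and all smooth $n$-forms $\phi$
\begin{equation}\label{transport}
 T_t(\phi)-T_0(\phi)=\int_0^t\!\!\int\d\phi(V\wedge\xi)\,\d\mu_r\,\d r .
\end{equation}
\item \textit{(De Giorgi's inequality).} With $E[\mu_0]:=E[T_0]$, we have
\begin{equation}\label{degiorgi}
 E[\mu_t]+\frac12\int_s^t\!\!\int|V|^2\,\d\mu_r\,\d r+\frac12\int_s^t|\partial E|^2(\mu_r)\,\d r\le E[\mu_s]
\end{equation}
for all $0\le s<t$ outside a null set of positive times.
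\end{enumerate}
\end{definition}

\begin{remark}[First consequences]\label{first}
We use two theorems of Federer and Fleming \cite[4.2.17, 4.4.2]{Federer}: integral cycles in $M$ with a given mass bound form a compact set for the flat norm, and integral cycles sufficiently close in the flat norm are homologous. By \eqref{transport}, the map $t\mapsto T_t$ is weakly continuous. By \eqref{compatibility} and \eqref{degiorgi}, $E[T_t]\le E[T_0]$ for almost every $t$, and hence for all $t$. So $T_t$ is continuous in the flat norm and homologous to $T_0$. Moreover, for forms depending smoothly on time,
\begin{equation}\label{transport2}
 T_t(\phi_t)-T_0(\phi_0)=\int_0^t\!\!\int\big(\partial_r\phi(\xi)+\d\phi(V\wedge\xi)\big)\,\d\mu_r\,\d r .
\end{equation}
This follows from the product rule for $\phi=\sum_ia_i(t)\phi^i$, and by density in general.
\end{remark}

We can now state the existence result. The scheme is defined in Sections \ref{step}--\ref{iteration}.

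\begin{theorem}[Global Lagrangian solutions from minimizing movements]\label{thm1}
Let $T_0$ be a Lagrangian cycle in $M$, and let $h,\alpha\to0$ along a sequence with $h/\alpha\to0$. Up to a subsequence, the minimizing movements scheme for the area and the proxy \eqref{proxy} converges to a varifold solution $(T,\mu)$ with initial datum $T_0$, defined for all times. Each $T_t$ is a flat limit of images of $T_0$ under Hamiltonian diffeomorphisms. In addition, for almost every $t$,
\begin{equation}\label{motionlaw}
 \delta\mu_t(X_\psi)=-\int V\cdot X_\psi\,\d\mu_t\qquad\forall\psi\in C^\infty(M),
\end{equation}
and for all $0\le s<t$ outside a null set of positive times,
\begin{equation}\label{energy}
 E[\mu_t]+\int_s^t\!\!\int|V|^2\,\d\mu_r\,\d r\le E[\mu_s].
\end{equation}
\end{theorem}

The next results apply to all varifold solutions, however they are obtained.

\begin{theorem}[Weak-strong uniqueness and stability]\label{thm2}
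Let $(L_t)_{t\in[0,t^*]}$ be a smooth Mean Curvature Flow of closed, embedded, graded Lagrangians. Let $\Z_t\subset\G$ be the set of oriented tangent planes of $L_t$, and set $\mathcal D_t[\mu]:=\int\dist^2(\cdot,\Z_t)\,\d\mu$. There is $C$, depending only on $M$ and $(L_t)$, such that every varifold solution satisfies
\begin{equation}\label{stability}
 \mathcal D_t[\mu_t]\le C\,\mathcal D_0[\mu_{T_0}]\qquad\text{for almost every }t\in(0,t^*).
\end{equation}
If $T_0=L_0$, then $T_t=L_t$ for all $t\in[0,t^*]$, while $\mu_t=\mu_{L_t}$ and $V=H$ for almost every such $t$.

Moreover, if $h/\alpha$ is small enough, the iterates $T^h_m$ of the scheme satisfy
\begin{equation}\label{rate}
 \mathcal D_{mh}[\mu_{T^h_m}]\le C'\big(\mathcal D_0[\mu_{T_0}]+\alpha+\sqrt{h/\alpha}\,\big)\qquad\text{for }mh\le t^*,
\end{equation}
with $C'$ independent of $h$, $\alpha$ and $m$.
\end{theorem}

\begin{theorem}[Consistency in the presence of singularities]\label{thm3}
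Let $(T,\mu)$ be a varifold solution, $I\subset(0,\infty)$ a bounded open interval, and $S\subset I\times M$ relatively closed. Let $R$ be a smooth, relatively closed submanifold of $(I\times M)\setminus S$, transversal to the time slices, whose slices $R_t$ are continuously oriented Lagrangians. Assume that
\begin{enumerate}
\item $\mu_t=\mu_{R_t}$ for almost every $t\in I$;
\item $H=J\nabla^{R_t}\theta$ for a smooth bounded function $\theta:R\to\R$;
\item $\int_I\mathcal H^n(\{x\in R_t:\dist((t,x),S)<r\})\,\d t\le Cr^2$ for all $r>0$.
\end{enumerate}
Then $R_t$ moves by mean curvature and $V=H$. Furthermore, $\mu$ is a Brakke flow without loss of mass across $S$: for almost every $t\in I$ we have $\delta\mu_t(X)=-\int H\cdot X\,\d\mu_t$ for all $C^1$ vector fields $X$ on $M$, and
\begin{equation}\label{brakke}
 \int_I\!\int\big(\partial_t\varphi+H\cdot\nabla\varphi-\varphi|H|^2\big)\,\d\mu_t\,\d t=0\qquad\forall\varphi\in C^1_c(I\times M).
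\end{equation}
\end{theorem}

For $n\ge2$, assumption (3) allows finitely many singular points that move with bounded speed and have bounded area ratios.

\begin{corollary}[Long-time behavior]\label{cor}
For every varifold solution there are times $t_j\to\infty$ such that $(T_{t_j},\mu_{t_j})$ converges to a couple $(T_\infty,\mu_\infty)$ satisfying \eqref{compatibility}. Here $T_\infty$ is a Lagrangian cycle homologous to $T_0$, and $\mu_\infty$ is Hamiltonian stationary, that is, $\delta\mu_\infty(X_\psi)=0$ for all $\psi$. If $M$ is Calabi-Yau and the constant family $\mu_\infty=\mu_{R_\infty}$ satisfies the assumptions of Theorem \ref{thm3}, then every component of $R_\infty$ is special Lagrangian.
\end{corollary}

\begin{remark}[Continuation of classical flows]\label{continuation}
Every smooth MCF of closed oriented immersed Lagrangians on a bounded interval $[0,t^*)$, embedded at time zero, extends to a global varifold solution. Indeed, let $\mu_t$ be the image of the induced area measure under the Gauss map, and let $V(t,x,\xi)$ be the average of $H$ over the sheets through $(x,\xi)$. Both $\int|V|^2\d\mu_t$ and $|\partial E|^2(\mu_t)$ are at most $\int|H|^2$, so Definition \ref{weaksol} holds up to $t^*$. By \eqref{transport}, $T_t$ converges as $t\to t^*$ to a Lagrangian cycle of mass at most $\lim_{t\to t^*}E[\mu_t]$. It suffices to restart from this cycle with Theorem \ref{thm1}.
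\end{remark}

\begin{remark}[On the scope of the results]\label{limits}
The cycles $T_t$ are integer rectifiable, but we do not show that the varifolds $\mu_t$ are. Outside the settings of Theorems \ref{thm2} and \ref{thm3}, we control the first variation only along Hamiltonian fields, as in \cite{SchoenWolfson}, and we obtain neither Brakke's inequality nor bounds on the phase. Theorem \ref{thm2} stops at the first self-intersection. Its grading assumption cannot be dropped: a small circle in a flat torus has zero slope, so both the static and the shrinking circle are varifold solutions.
\end{remark}

\section{Proof of Theorem \ref{thm1}}

Fix an integer $k>n+3$, so that $H^k(M)$ embeds compactly in $C^3(M)$. We normalize its scalar product $(\cdot,\cdot)_k$ so that $\|u\|_{C^3}\le\|u\|_k$. Let $h,\alpha\in(0,1)$ and set
\[
 E_0:=E[T_0],\qquad\eps:=\sqrt{h/\alpha}.
\]
In this section $C$ depends only on $M$, $k$ and $E_0$, and $\eps$ is small in terms of these.

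\subsection{A single discrete step}\label{step}
Let $T$ be a Lagrangian cycle with $E[T]\le E_0$. The regularized metric at $T$ is
\[
 \langle u,\psi\rangle_T:=\int P_\xi\nabla u\cdot P_\xi\nabla\psi\,\d\mu_T+\alpha(u,\psi)_k,\qquad u,\psi\in H^k(M).
\]
Its norm satisfies
\begin{equation}\label{coercive}
 \sqrt\alpha\,\|u\|_k\le\|u\|_T\le C\|u\|_k .
\end{equation}
Hence there is a unique $\bar f\in H^k(M)$ with
\begin{equation}\label{riesz}
 \langle\bar f,\psi\rangle_T=-\delta\mu_T(X_\psi)\qquad\forall\psi\in H^k(M).
\end{equation}
Let $\Phi^u_r$ be the flow of $X_u$. Minimizing $E[S]+\frac1{2h}d_\alpha^2(T,S)$ amounts to minimizing
\begin{equation}\label{problem}
 \mathcal F_T(u):=E\big[(\Phi^u_1)_\#T\big]+\frac1{2h}\|u\|_T^2\qquad\text{over }u\in H^k(M).
\end{equation}

\begin{lemma}\label{onestep}
Problem \eqref{problem} has a minimizer. For any minimizer $u$, the function $f:=u/h$ and the cycle $T^+:=(\Phi^u_1)_\#T$ satisfy $\|u\|_k\le C\eps$ and
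\begin{align}
 \|f-\bar f\|_T&\le C\eps\|f\|_T,\label{EL}\\
 E[T^+]+(1-C\eps)h\|f\|_T^2&\le E[T].\label{sharp}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{coercive}, a minimizing sequence has a subsequence converging weakly in $H^k$ and strongly in $C^3$. The corresponding flows converge in $C^1$, so the first term of $\mathcal F_T$ converges by the area formula. The second term is lower semicontinuous, so a minimizer $u$ exists. From $\mathcal F_T(u)\le\mathcal F_T(0)\le E_0$ we get $\|u\|_k^2\le2E_0\eps^2$.

Testing \eqref{riesz} with $\bar f$ gives $\alpha\|\bar f\|_k^2\le C\|\bar f\|_k$, that is, $\|h\bar f\|_k\le C\eps^2$. Thus Lemma \ref{taylor} applies to both $hf$ and $h\bar f$. For $w\in\{f,\bar f\}$, it yields together with \eqref{coercive} and \eqref{riesz}
\begin{equation}\label{expansion}
 E\big[(\Phi^{hw}_1)_\#T\big]=E[T]-h\langle\bar f,w\rangle_T+\mathcal R(w),\qquad|\mathcal R(w)|\le Ch^2\|w\|_k^2\le Ch\eps^2\|w\|_T^2 .
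\end{equation}
Consequently
\[
 \mathcal F_T(hw)=E[T]-\frac h2\|\bar f\|_T^2+\frac h2\|w-\bar f\|_T^2+\mathcal R(w).
\]
The inequality $\mathcal F_T(hf)\le\mathcal F_T(h\bar f)$ now implies
\[
 \|f-\bar f\|_T^2\le C\eps^2\big(\|f\|_T^2+\|\bar f\|_T^2\big)\le C\eps^2\big(\|f\|_T^2+\|f-\bar f\|_T^2\big),
\]
which gives \eqref{EL} for small $\eps$. In turn, \eqref{EL} gives $\langle\bar f,f\rangle_T\ge(1-C\eps)\|f\|_T^2$, and \eqref{sharp} follows from \eqref{expansion} with $w=f$.
\end{proof}

\subsection{Iterative scheme and interpolants}\label{iteration}
Set $T^h_0:=T_0$ and $t_m:=mh$. Given $T^h_{m-1}$, choose a minimizer $u_m=hf_m$ of $\mathcal F_{T^h_{m-1}}$ and put $T^h_m:=(\Phi^{u_m}_1)_\#T^h_{m-1}$. By \eqref{sharp}, the mass stays below $E_0$, so all steps are well defined. We abbreviate $a_m:=\|f_m\|_{T^h_{m-1}}$. For $t\in[t_{m-1},t_m)$ we define
\[
 T^h(t):=T^h_{m-1},\qquad\mu^h_t:=\mu_{T^h_{m-1}},\qquad V^h(t,x,\xi):=JP_\xi\nabla f_m(x).
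\]
Each $T^h(t)$ is the image of $T_0$ under a Hamiltonian diffeomorphism of class $C^2$.

\subsection{Global energy estimates}
On $[t_{m-1},t_m)$ we have $\int|V^h|^2\d\mu^h_t\le a_m^2$. Summing \eqref{sharp}, we see that $t\mapsto E[\mu^h_t]$ is nonincreasing, that
\begin{equation}\label{apriori}
 \int_0^\infty\!\!\int|V^h|^2\,\d\mu^h_t\,\d t\le\sum_{m\ge1}ha_m^2\le2E_0,
\end{equation}
and that, for $0\le s<t-h$,
\begin{equation}\label{discreteenergy}
 E[\mu^h_t]+(1-C\eps)\int_s^{t-h}\!\!\int|V^h|^2\,\d\mu^h_r\,\d r\le E[\mu^h_s].
\end{equation}

\subsection{Approximate equations}
By \eqref{taylor2}, \eqref{normalpart} and \eqref{coercive}, every smooth $n$-form $\phi$ satisfies
\begin{equation}\label{steptransport}
 \Big|T^h_m(\phi)-T^h_{m-1}(\phi)-\int_{t_{m-1}}^{t_m}\!\int\d\phi(V^h\wedge\xi)\,\d\mu^h_r\,\d r\Big|\le C\eps^2ha_m^2\|\phi\|_{C^2}.
\end{equation}
We sum over $m$ and use \eqref{apriori}. The last, incomplete time interval is estimated by the Cauchy-Schwarz inequality. For all $t\ge0$ this gives
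\begin{equation}\label{discretetransport}
 \Big|T^h(t)(\phi)-T_0(\phi)-\int_0^t\!\!\int\d\phi(V^h\wedge\xi)\,\d\mu^h_r\,\d r\Big|\le C\big(\eps^2+\sqrt h\big)\|\phi\|_{C^2}.
\end{equation}
Next, let $t\in[t_{m-1},t_m)$, and let $\bar f_m$ solve \eqref{riesz} for $T=T^h_{m-1}$. By \eqref{normalpart}, \eqref{EL} and \eqref{coercive},
\begin{equation}\label{discretelaw}
 \Big|\delta\mu^h_t(X_\psi)+\int V^h\cdot X_\psi\,\d\mu^h_t\Big|
 =\big|\langle f_m-\bar f_m,\psi\rangle_{T^h_{m-1}}-\alpha(f_m,\psi)_k\big|\le C(\eps+\sqrt\alpha)\,a_m\|\psi\|_k .
\end{equation}

\subsection{Limit as \texorpdfstring{$h,\alpha\to0$}{h and alpha tend to 0}}

\subsubsection{Compactness of the varifolds and of the velocities}
Since $\G$ is compact and $E[\mu^h_t]\le E_0$, a subsequence of $\mu^h_t\,\d t$ converges weakly* on $[0,\infty)\times\G$. The time marginal of the limit is at most $E_0\,\d t$, so the limit has the form $\mu_t\,\d t$. By Helly's theorem, we may assume that $E[\mu^h_t]\to\bar E(t)$ for every $t\ge0$, where $\bar E(0)=E_0$. Testing with functions of time only, we find
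\begin{equation}\label{helly}
 \bar E(t)=E[\mu_t]\qquad\text{for almost every }t>0.
\end{equation}

We now use \cite[Theorem 4.4.2]{Hutchinson}. It states that if Radon measures $\nu_j$ converge weakly* to $\nu$ and $\int|W_j|^2\d\nu_j$ is bounded, then $W_j\nu_j\rightharpoonup W\nu$ along a subsequence, with $\int_U|W|^2\d\nu\le\liminf_j\int_U|W_j|^2\d\nu_j$ for open sets $U$. By \eqref{apriori}, we obtain a square integrable field $V$ with
\[
 V^h\mu^h_t\,\d t\rightharpoonup V\mu_t\,\d t .
\]
Testing with fields of the form $P_\xi Y$ shows that $P_\xi V=0$.

\subsubsection{Limit cycles and admissibility}
By \eqref{apriori}, the measure $|V^h|\mu^h_t\,\d t$ gives mass at most $C\sqrt\delta$ to any time interval of length $\delta$. Hence the integral in \eqref{discretetransport} converges for every $t$. Therefore $T^h(t)$ converges weakly, for every $t$, to a current $T_t$ satisfying \eqref{transport}. By the compactness theorem recalled in Remark \ref{first}, the convergence holds in the flat norm and $T_t$ is a Lagrangian cycle. We multiply the identity $T^h(t)(\phi)=\int\phi(\xi)\,\d\mu^h_t$ by a test function of time, integrate and pass to the limit. Letting $\phi$ run through a countable dense set gives \eqref{compatibility}.

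\subsubsection{The motion law}
We multiply \eqref{discretelaw} by $|\chi|$, where $\chi\in C_c((0,\infty))$, and integrate in time. By \eqref{apriori}, the right-hand side tends to zero. Thus
\[
 \int_0^\infty\chi(t)\Big(\delta\mu_t(X_\psi)+\int V\cdot X_\psi\,\d\mu_t\Big)\d t=0 .
\]
Using a countable set of smooth functions $\psi$ that is dense in $C^2(M)$, we obtain \eqref{motionlaw}.

\subsubsection{Validity of the energy dissipation inequality}
Let $0\le s<t'<t$. By \eqref{discreteenergy} and lower semicontinuity,
\[
 \bar E(t)+\int_s^{t'}\!\!\int|V|^2\,\d\mu_r\,\d r\le\bar E(s).
\]
Letting $t'\to t$ and using \eqref{helly} proves \eqref{energy}. Finally, \eqref{motionlaw}, \eqref{normalpart} and Young's inequality give $|\partial E|^2(\mu_t)\le\int|V|^2\d\mu_t$ for almost every $t$. So \eqref{energy} implies \eqref{degiorgi}, and Theorem \ref{thm1} is proved. \qed

\section{Proof of Theorem \ref{thm2}}

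Let $\phi$, $\psi$, $F$ and $Z$ be given by Lemma \ref{calibration}. Constants may now depend on the flow $(L_t)$.

\subsection{The relative energy inequality}
By \eqref{compatibility}, for almost every $t$,
\[
 \mathcal E(t):=\int F(t,\cdot)\,\d\mu_t=E[\mu_t]-T_t(\phi_t).
\]
We define $\mathcal E(0)$ in the same way with $\mu_{T_0}$. By \eqref{comparable}, $\mathcal E$ is comparable to $\mathcal D$.

We use \eqref{degiorgi} with $s=0$, bound the slope from below by inserting $\psi_r$ in \eqref{slope}, and subtract \eqref{transport2}. This yields
\[
 \mathcal E(t)-\mathcal E(0)\le\int_0^t\!\!\int\Big(-\frac12|V|^2+\Div_\xi X_\psi+\frac12|P_\xi\nabla\psi|^2-\partial_r\phi(\xi)-\d\phi(V\wedge\xi)\Big)\d\mu_r\,\d r .
\]
Since $T_r$ is a cycle, $\int\d(\iota_{X_\psi}\phi)(\xi)\,\d\mu_r=0$ for almost every $r$. Hence \eqref{pointwise} gives
\begin{equation}\label{relative}
 \mathcal E(t)+\frac12\int_0^t\!\!\int|V-Z|^2\,\d\mu_r\,\d r\le\mathcal E(0)+C\int_0^t\mathcal E(r)\,\d r
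\end{equation}
for almost every $t\in(0,t^*)$. Gronwall's lemma proves \eqref{stability}.

\subsection{Uniqueness}
If $T_0=L_0$, then $\mathcal E=0$ almost everywhere, so $\mu_t$ is concentrated on $\Z_t$ for almost every $t$. Thus $T_t$ is supported in $L_t$ for almost every $t$, and for all $t$ by continuity. By the constancy theorem \cite[4.1.31]{Federer}, an integral $n$-cycle supported in a closed oriented $n$-dimensional submanifold is a sum of integer multiples of its components. These multiplicities depend continuously on $t$ and equal one at $t=0$. Hence $T_t=L_t$. A measure on $\Z_t$ is determined by the current it defines through \eqref{compatibility}, so $\mu_t=\mu_{L_t}$. Finally, \eqref{relative} gives $V=Z=H$.

\subsection{Error estimate for the scheme}
Set $\mathcal E_m:=E[T^h_m]-T^h_m(\phi_{t_m})$. In the next two displays, $\mu^h$, $V^h$, $\psi$ and $\phi$ without a subscript are evaluated at $t_{m-1}$. By \eqref{riesz} and Young's inequality, with norms taken at $T^h_{m-1}$, we have $\frac12\|\bar f_m\|^2\ge-\delta\mu^h(X_\psi)-\frac12\|\psi\|^2$. By \eqref{EL}, $\|\bar f_m\|^2\le(1+C\eps)a_m^2$. We use these bounds for one half of the dissipation in \eqref{sharp}, and $\int|V^h|^2\d\mu^h\le a_m^2$ for the other half:
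\[
 E[T^h_m]-E[T^h_{m-1}]\le h\int\Big(-\frac12|V^h|^2+\Div_\xi X_\psi+\frac12|P_\xi\nabla\psi|^2\Big)\d\mu^h+Ch(\alpha+\eps a_m^2).
\]
By \eqref{steptransport}, the smoothness of $\phi$ in time, and $h\le\eps$,
\[
 \Big|T^h_m(\phi_{t_m})-T^h_{m-1}(\phi_{t_{m-1}})-h\int\big(\partial_t\phi(\xi)+\d\phi(V^h\wedge\xi)\big)\d\mu^h\Big|\le Ch\eps(1+a_m^2).
\]
Applying \eqref{pointwise} as before, we obtain $\mathcal E_m\le(1+Ch)\mathcal E_{m-1}+Ch(\alpha+\eps+\eps a_m^2)$. Iterating and using \eqref{apriori} proves \eqref{rate}. \qed

\section{Proofs of Theorem \ref{thm3} and Corollary \ref{cor}}

Throughout, $\chi\in C^1_c(I)$ is nonnegative, and $\iint$ denotes integration over $R$ with respect to $\mu_t\,\d t$.

\subsection{Identification of the velocity}
Let $V^R$ be the normal velocity of the smooth family $R_t$. For forms $\phi$ compactly supported in $(I\times M)\setminus S$, the identity $\iint(\partial_t\phi(\xi)+\d\phi(W\wedge\xi))=0$ holds for $W=V^R$. By \eqref{transport2}, it also holds for $W=V$.

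Let $Y$ be a smooth compactly supported field on $R$, normal to the slices. Choose a smooth function $\ell$, compactly supported away from $S$, such that $\ell=0$ and $\nabla_x\ell=Y$ on $R$. Choose a smooth form $\sigma$ with $\sigma(\xi)=1$ on the support of $Y$. For $\phi=\ell\sigma$ we have $\d\phi(W\wedge\xi)=Y\cdot W$ on $R$. Hence $\iint Y\cdot(V-V^R)=0$, and $V=V^R$ almost everywhere.

\subsection{Cutting off the singular set}
Let $\varrho:=\dist(\cdot,S)$ and, for $\delta\in(0,\frac12)$,
\[
 \eta=\eta_\delta:=\min\Big\{1,\frac{(\log(\varrho/\delta^2))_+}{\log(1/\delta)}\Big\},
\]
with $\eta=1$ if $S$ is empty. Then $\eta$ vanishes near $S$, and $\eta\to1$ on $R$ as $\delta\to0$. Its local Lipschitz constant $\mathrm{lip}\,\eta$ in space-time is at most $(\varrho\log(1/\delta))^{-1}$, and vanishes unless $\delta^2\le\varrho\le\delta$. Summing assumption (3) over dyadic values of $\varrho$, we find
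\begin{equation}\label{capacity}
 \iint(\mathrm{lip}\,\eta)^2\le\frac C{\log(1/\delta)}\to0\qquad\text{as }\delta\to0 .
\end{equation}

\subsection{The slope controls the mean curvature}
In this subsection, gradients are taken along $R_t$. A smooth compactly supported function $\psi$ on $R_t$ extends to a smooth function on $M$ that vanishes near the time slice of $S$. For almost every $t$, it satisfies $-\delta\mu_t(X_\psi)=\int H\cdot X_\psi\,\d\mu_t=\int\nabla\theta\cdot\nabla\psi\,\d\mu_t$. Therefore
\[
 \int\Big(\nabla\theta\cdot\nabla\psi-\frac12|\nabla\psi|^2\Big)\d\mu_t\le\frac12|\partial E|^2(\mu_t).
\]
By density, this holds for $\psi=\eta^2\theta$. The integrand then equals
\[
 \Big(\eta^2-\frac{\eta^4}2\Big)|\nabla\theta|^2+2\eta(1-\eta^2)\theta\,\nabla\theta\cdot\nabla\eta-2\eta^2\theta^2|\nabla\eta|^2 .
\]
As $\theta$ is bounded, this is at least $(\frac12-\kappa)\eta^2|H|^2-C_\kappa|\nabla\eta|^2$ for every $\kappa\in(0,\frac12)$. We integrate against $\chi$, let $\delta\to0$ using \eqref{capacity} and Fatou's lemma, and then let $\kappa\to0$. We obtain
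\begin{equation}\label{Hbound}
 \iint\chi|H|^2\le\int_I\chi\,|\partial E|^2(\mu_t)\,\d t .
\end{equation}
In particular, $H$ is square integrable on $R$, by \eqref{degiorgi}.

\subsection{Chain rule and conclusion}
Let $\varphi\in C^1_c(I\times M)$. Since $\varphi\eta$ is Lipschitz and compactly supported on $R$, the transport formula for smooth surfaces gives
\[
 \iint\big((\partial_t+V\cdot\nabla)(\varphi\eta)-\varphi\eta\,H\cdot V\big)=0 .
\]
Here $\partial_t+V\cdot\nabla$ is a derivative along $R$, and $|(\partial_t+V\cdot\nabla)\eta|\le(1+|V|)\,\mathrm{lip}\,\eta$. By \eqref{capacity} we may let $\delta\to0$:
\begin{equation}\label{chain}
 \iint\big(\partial_t\varphi+V\cdot\nabla\varphi-\varphi\,H\cdot V\big)=0 .
\end{equation}
We take $\varphi=\chi$ and use \eqref{degiorgi} in distributional form, followed by \eqref{Hbound}:
\[
 \iint\chi\,H\cdot V=\int_I\chi'E[\mu_t]\,\d t\ge\frac12\iint\chi|V|^2+\frac12\int_I\chi\,|\partial E|^2(\mu_t)\,\d t\ge\frac12\iint\chi\big(|V|^2+|H|^2\big).
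\]
Thus $\iint\chi|V-H|^2\le0$, so $V=H$, and \eqref{chain} becomes \eqref{brakke}. Lastly, for a $C^1$ vector field $X$ on $M$ we have $\iint\chi\,(\Div_\xi(\eta X)+\eta H\cdot X)=0$. Letting $\delta\to0$ and using a countable dense set of fields $X$, we identify $H$ with the generalized mean curvature of $\mu_t$ for almost every $t$. This proves Theorem \ref{thm3}. \qed

\subsection{Long-time behavior}
By \eqref{degiorgi}, $|\partial E|^2(\mu_t)$ is integrable on $(0,\infty)$. Choose $t_j\to\infty$ at which \eqref{compatibility} and $E[\mu_{t_j}]\le E[T_0]$ hold, and such that $|\partial E|(\mu_{t_j})\to0$. By Remark \ref{first}, a subsequence converges to a compatible couple $(T_\infty,\mu_\infty)$, with $T_\infty$ homologous to $T_0$. Lower semicontinuity gives $|\partial E|(\mu_\infty)=0$. Replacing $\psi$ by $\lambda\psi$ in \eqref{slope} and letting $\lambda\to0^\pm$, we get $\delta\mu_\infty(X_\psi)=0$.

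If $\mu_\infty=\mu_{R_\infty}$, the constant couple is a varifold solution with $V=0$, and Theorem \ref{thm3} gives $H=0$. So the phase is constant on each component of $R_\infty$, which proves Corollary \ref{cor}. \qed

\appendix

\section{A lemma on Hamiltonian push-forwards}

\begin{lemma}\label{taylor}
Let $T$ be a Lagrangian cycle and let $\|u\|_{C^3}\le1$. Then $T^+:=(\Phi^u_1)_\#T$ is a Lagrangian cycle and, with $C$ depending only on $M$,
\begin{align}
 \big|E[T^+]-E[T]-\delta\mu_T(X_u)\big|&\le C\|u\|_{C^3}^2E[T],\label{taylor1}\\
 \Big|T^+(\phi)-T(\phi)-\int\d\phi(X_u\wedge\xi)\,\d\mu_T\Big|&\le C\|u\|_{C^3}^2\|\phi\|_{C^2}E[T]\label{taylor2}
\end{align}
for all smooth $n$-forms $\phi$.
\end{lemma}

\begin{proof}
The maps $\Phi^u_r$ are $C^2$ diffeomorphisms preserving $\omega$. So $T^r:=(\Phi^u_r)_\#T$ is a Lagrangian cycle, and $\Phi^u_r$ induces a flow $\widehat\Phi_r$ on $\G$, whose speed is at most $C\|u\|_{C^2}$. By the area formula,
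\[
 \mu_{T^r}=(\widehat\Phi_r)_\#(\mathcal J_r\,\mu_T),\qquad\mathcal J_r=\exp\int_0^r(\Div_\xi X_u)\circ\widehat\Phi_{r'}\,\d r' .
\]
Hence, for $G\in C^1(\G)$ and $r\in[0,1]$,
\begin{equation}\label{lip}
 \Big|\int G\,\d\mu_{T^r}-\int G\,\d\mu_T\Big|\le C\|u\|_{C^2}\|G\|_{C^1}E[T].
\end{equation}
Moreover, by the formula for $\mathcal J_r$, and by Cartan's formula together with $\partial T^r=0$,
\[
 \frac{\d}{\d r}E[T^r]=\int\Div_\xi X_u\,\d\mu_{T^r},\qquad\frac{\d}{\d r}T^r(\phi)=\int\d\phi(X_u\wedge\xi)\,\d\mu_{T^r}.
\]
It remains to apply \eqref{lip} to these two integrands and to integrate in $r$.
\end{proof}

\section{On the calibration of a graded Lagrangian flow}

The following lemma is a version, in codimension $n$, of the gradient flow calibrations of \cite{FHLS,HenselLaux}. The grading is what allows us to extend the velocity to a Hamiltonian field.

\begin{lemma}\label{calibration}
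Let $(L_t)$ be as in Theorem \ref{thm2}. There are $n$-forms $\phi_t$ and functions $\psi_t$, smooth on $[0,t^*]\times M$, and constants $c,C>0$, such that $F(t,x,\xi):=1-\phi_t(\xi)$ satisfies
\begin{equation}\label{comparable}
 c\,\dist^2(\cdot,\Z_t)\le F(t,\cdot)\le C\,\dist^2(\cdot,\Z_t)\qquad\text{on }\G .
\end{equation}
The field $Z(t,x,\xi)$ defined by $Z\cdot Y=-\d\phi_t(Y\wedge\xi)$ for $Y\in T_xM$ equals $H$ on $\Z_t$. Moreover, for all $(t,x,\xi)\in[0,t^*]\times\G$ and all $V\in T_xM$,
\begin{equation}\label{pointwise}
 -\frac12|V|^2+\Div_\xi X_\psi+\frac12|P_\xi\nabla\psi|^2-\partial_t\phi(\xi)-\d\phi(V\wedge\xi)-\d(\iota_{X_\psi}\phi)(\xi)\le CF-\frac12|V-Z|^2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Construction.} Choose $\rho\in(0,1)$ smaller than the normal injectivity radius of every $L_t$. On the $\rho$-neighborhood of $L_t$, let $\pi_t$ be the nearest point projection and let $q:=\dist^2(\cdot,L_t)$. Let $\tau_t(x)$ be the parallel transport of the orientation of $L_t$ along the normal geodesic from $\pi_t(x)$ to $x$. These objects are smooth in $(t,x)$. So is the grading $\theta_t$, once it is normalized to have zero mean on each component. Take a smooth nonincreasing $\zeta:[0,\infty)\to[0,1]$ with $\zeta(q)=1-q$ near $0$ and $\zeta(q)=0$ for $q\ge\rho^2/2$. Set
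\[
 \phi_t(\xi):=\zeta(q)\,\tau_t\cdot\xi,\qquad\psi_t:=\zeta(q)\,\theta_t\circ\pi_t,\qquad B:=X_\psi .
\]
Then $F=1-\zeta+\frac\zeta2|\xi-\tau_t|^2$, which gives \eqref{comparable}. On $L_t$ we have $B=J\nabla\theta_t=H$, so the flow of $B$ carries $L_0$ onto $L_t$.

\emph{The field $Z$.} Let $\Psi_r$ be the flow of a smooth vector field $Y$ on $M$. The function
\[
 r\mapsto\mathcal H^n(\Psi_r(L_t))-\int_{\Psi_r(L_t)}\phi_t
\]
is nonnegative and vanishes at $r=0$. Its derivative there is $\int_{L_t}(Z-H)\cdot Y\,\d\mathcal H^n$, which must vanish. Thus $Z=H$ on $\Z_t$. The smooth field $Z-B^\perp$, where $B^\perp:=(I-P_\xi)B$, therefore vanishes on $\Z_t$. By \eqref{comparable},
\begin{equation}\label{firstorder}
 |Z-B^\perp|^2\le CF .
\end{equation}

\emph{A second order cancellation.} Extend $F$ to all nonzero $n$-vectors by $F:=|\xi|-\phi_t(\xi)$. Then $F\ge0$, and $F$ vanishes on the manifold
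\[
 \mathcal C:=\{(t,x,\lambda\tau_t(x)):\ t\in[0,t^*],\ x\in L_t,\ \lambda>0\}.
\]
Hence the differential of $F$ vanishes on $\mathcal C$ (at $t=0$ and $t=t^*$ by continuity). Let $\widehat B$ generate the action of the flow of $B$ on $n$-vectors, and set $W:=\partial_t+\widehat B$. This field is tangent to $\mathcal C$, because the flow of $B$ transports $L_t$. In local coordinates,
\[
 \partial_i(WF)=W(\partial_iF)+(\partial_iW^j)\,\partial_jF .
\]
Both terms vanish on $\mathcal C$: the first because $\partial_iF=0$ along $\mathcal C$ and $W$ is tangent, the second because $\partial_jF=0$. So $WF$ vanishes on $\mathcal C$ together with its differential. On $\G$, Taylor's formula and \eqref{comparable} then give
\begin{equation}\label{secondorder}
 WF=\Div_\xi B-\partial_t\phi(\xi)-(\mathcal L_B\phi)(\xi)\le CF,
\end{equation}
where $\mathcal L_B$ is the Lie derivative.

\emph{Conclusion.} We have $P_\xi Z=0$ by the definition of $Z$, and $|P_\xi\nabla\psi|=|B^\perp|$ by \eqref{normalpart}. Cartan's formula gives $\d(\iota_B\phi)(\xi)=(\mathcal L_B\phi)(\xi)+Z\cdot B^\perp$. Thus the left-hand side of \eqref{pointwise} equals
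\[
 WF-\frac12|V|^2+Z\cdot V+\frac12|B^\perp|^2-Z\cdot B^\perp=WF-\frac12|V-Z|^2+\frac12|Z-B^\perp|^2 .
\]
The claim follows from \eqref{firstorder} and \eqref{secondorder}.
\end{proof}

\end{document}
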